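# Generic regularity for random matrices with external source

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the limiting eigenvalue density of the Hermitian matrix model with an external source of full rank and a real analytic, not necessarily convex, external field $V$. We prove that generically this density lives on finitely many intervals, is positive inside them, and vanishes like a square root at every endpoint. More precisely, the pairs $(\alpha,\beta)$ for which this fails in the field $V(x)+\alpha x+\beta x^2$ lie on countably many Lipschitz curves. The source may have any limiting distribution that is supported on finitely many points and intervals and has density bounded below on the intervals. We prove the same result for the two-matrix model with real analytic potentials. Together with a structure theorem valid for every $V$, this gives counterparts for coupled matrices of the theorems of Deift–Kriecherbauer–McLaughlin and Kuijlaars–McLaughlin.

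## 1 Introduction

Let $A=A_n$ be deterministic $n\times n$ Hermitian matrices of bounded norm whose empirical eigenvalue distributions converge to a measure $\nu$. The matrix model with external source $A$ is the probability measure
$$\frac1{Z_n}\exp\big(-n\operatorname{Tr}[V(M)-AM]\big)\,dM \tag{1.1}$$
on Hermitian matrices. We assume that $V$ is real analytic and
$$V(x)/|x|\to+\infty\qquad\text{as }|x|\to\infty. \tag{1.2}$$
The empirical eigenvalue distribution of $M$ converges in probability to a measure $\mu_V$. Its description goes back to Matytsin [Ma], and was made rigorous by Guionnet and Zeitouni [GZ, Gu].

The model was introduced in [BH, ZJ]. Its fine asymptotic analysis depends on the shape of $\mu_V$. We call a measure *regular* if

1. it has a continuous density $\psi$, and its support is a finite union of disjoint closed intervals;
2. $\psi>0$ in the interior of the support;
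3. at each endpoint $e$, the ratio $\psi(x)/\sqrt{|x-e|}$ has a finite non-zero limit from within the support.

These are the conditions under which one expects the sine kernel throughout the bulk and the Airy kernel at all edges.

For $A=0$ the situation is well understood. Deift, Kriecherbauer and McLaughlin [DKM] proved that the support consists of finitely many intervals. Kuijlaars and McLaughlin [KM] proved that regular fields are generic, and Colombo and Figalli [CF] treated non-analytic fields. These proofs use that $\mu_V$ solves a logarithmic equilibrium problem.

With a source, such a description is available only in special cases. For equispaced sources, Claeys and Wang obtained strong asymptotics of the multiple orthogonal polynomials [CW1], and later local universality [CW2]. Their analysis assumes one-cut regularity, which they verify for strongly convex $V$. In that model the eigenvalues interact in pairs, as in the framework of [BGK]. For sources with two distinct eigenvalues and polynomial $V$ there is a cubic spectral curve. It was analyzed in [BDK] in the symmetric case, and Martínez-Finkelshtein and Silva [MS] classified the possible local behaviors of its density. For the two-matrix model, [DKMo] gives a vector equilibrium problem when both potentials are even and one is quartic. To our knowledge, generic regularity has not been proved for a source of full rank with general $V$, or for the two-matrix model.

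We call $\nu$ *thick* if its support is a finite union of points and compact intervals, and there is $c>0$ with $\nu(I)\ge c|I|$ for every interval $I\subset\operatorname{supp}\nu$. Equispaced sources and sources with finitely many eigenvalues are thick. No smoothness of $\nu$ is required.

**Theorem 1.** *Let $V$ be real analytic and satisfy (1.2), and let $\nu$ be thick. Then $\mu_V$ is supported on finitely many intervals. It has a continuous density $\psi$, which is real analytic where it is positive and has finitely many zeros on the support. At each such zero $x_0$ we have $\psi(x)\sim c|x-x_0|^\gamma$ on the support, with $c>0$. At an endpoint, $2\gamma$ is an odd integer. At an interior point, either $\gamma$ is an even integer or $3\gamma\equiv\pm1 \pmod 6$.*

Our main result says that all zeros other than square root edges disappear outside a set of codimension one.

**Theorem 2.** *Let $V$ and $\nu$ be as in Theorem 1, and put $V_p(x)=V(x)+\alpha x+\beta x^2$ for $p=(\alpha,\beta)\in\mathbb R\times(0,\infty)$. The set of $p$ for which $\mu_{V_p}$ is not regular is contained in a countable union of Lipschitz curves.*

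In particular this set has Hausdorff dimension at most one, and for almost every $\alpha$ only countably many $\beta$ are exceptional.

The proof also applies when the source is itself random. The two-matrix model is
$$\frac1{Z_n}\exp\big(-n\operatorname{Tr}[V(M)+W(A)-AM]\big)\,dM\,dA. \tag{1.3}$$

**Theorem 3.** *Let $V,W$ be real analytic, with $V(x)/x^2\to+\infty$ and $W(x)/x^2\to+\infty$ as $|x|\to\infty$. The limiting eigenvalue distributions of $M$ and $A$ have continuous densities supported on finitely many intervals. The set of $p\in\mathbb R^2$ for which that of $M$ is not regular for the pair $(V_p,W)$ is contained in a countable union of Lipschitz curves. For almost every $(p,p')\in\mathbb R^4$, both distributions are regular for the pair $(V_p,W_{p'})$.*

*Remark 1.* Theorem 2 is sharp in two respects. The exceptional set can contain a line, and for sources that are not thick it can have interior points. See Appendix B.

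*Remark 2.* The definitions of regularity in [KM, CW1] also include a strict variational inequality off the support. That condition does not affect the density, and we do not address it. We also do not claim that every exponent in Theorem 1 occurs. In the setting of [MS], the only cubic exponents are $1/3$ and $5/3$.

#### Outline

In Section 2 we construct a spectral curve from the loop equations. In Section 3 we continue it through its real points and prove Theorem 1. Section 4 contains a comparison principle for height functions, which we use in Section 5 to prove Theorem 2. Section 6 treats the two-matrix model. Appendix A proves the one lemma that uses thickness, and Appendix B gives examples.

Several ingredients come from earlier work. Loop equations for the mixed resolvent are familiar from the two-matrix model [Ey, EO]. We use Biane's subordination [Bi] and the variational principle of [Ma, GZ, Gu]. The relation between height functions and complex curves is modeled on dimer limit shapes [KO, ADPZ], and the counting of level sets on the Radó–Kneser–Choquet theorem.

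The main new step is the transversality argument. The difference of the height functions for two values of $p$ has connected super- and sublevel sets. If both fields have nearby singularities of the same type, and one further real quantity agrees, this difference develops a saddle that its global structure does not allow. So that one quantity controls $p$.

## 2 Construction of the spectral curve

### 2.1 Loop equations

The eigenvalues of $M$ have density proportional to $\Delta(\lambda)^2I(\lambda)\prod e^{-nV(\lambda_j)}$. Here $I$ is the Harish-Chandra–Itzykson–Zuber integral, and $|\partial_j\log I|\le n\|A\|$. A polynomial $P$ of degree less than $n$ satisfies $|P(\lambda)|^2\le(C+C|\lambda|)^{2n}\int_0^1|P|^2$. Hence the conditional density of one eigenvalue, given the others, is at most
$$\exp\big(n[(C+\|A\|)(1+|\lambda|)-V(\lambda)]\big). \tag{2.1}$$
So $\|M\|,\|A\|\le R_0$ with probability tending to one, where $R_0$ is locally uniform in $p$. By the same bound, we may alter $V$ outside an arbitrarily large interval so that it equals $x^2/2$ near infinity, at a cost $o(1)$ in total variation.

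Adjoin an independent GUE matrix. Along subsequences, the normalized traces of all words in the three matrices converge jointly in distribution. Almost every value of the limit is the law of self-adjoint elements $\mathbf x,\mathbf a,\boldsymbol\sigma$ of a von Neumann algebra with trace $\tau$. We have $\|\mathbf x\|,\|\mathbf a\|\le R_0$, the law of $\mathbf a$ is $\nu$, and $\boldsymbol\sigma$ is a standard semicircular element free from $(\mathbf x,\mathbf a)$.

Let $\partial_{\mathbf x}$ and $\partial_{\boldsymbol\sigma}$ be the free difference quotients. Integration by parts gives
$$\tau\otimes\tau(\partial_{\mathbf x}P)=\tau\big(P\,(V'(\mathbf x)-\mathbf a)\big),\qquad \tau\otimes\tau(\partial_{\boldsymbol\sigma}P)=\tau(P\boldsymbol\sigma). \tag{2.2}$$
These identities hold almost surely, because inserting a polynomial in normalized traces in the integration by parts produces an error $O(n^{-2})$. By approximation, $P$ may contain resolvents and bounded Borel functions of $\mathbf a$. We fix such a triple and let $\mu$ be the law of $\mathbf x$.

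Put $R=(z-\mathbf x)^{-1}$ and $T=(w-\mathbf a)^{-1}$, and define
$$y(z)=V'(z)-\tau(R),\qquad K(z,w)=1-\tau(RT).$$
Taking $P=RT$ in (2.2), we obtain
$$(w-y(z))K(z,w)=E(z,w):=w-V'(z)+\tau\Big(\frac{V'(z)-V'(\mathbf x)}{z-\mathbf x}\,T\Big). \tag{2.3}$$
The function $E$ is holomorphic for $z$ in a complex neighborhood of $\mathbb R$ and $w\notin\operatorname{supp}\nu$. It does not vanish for large $w$. Therefore $y$ is bounded near each real point, and $\mu$ has a bounded density $\psi(x)=\pi^{-1}\operatorname{Im}y(x+i0)$.

Next take $P=[\mathbf x,Q]$, and write $\partial_{\mathbf x}Q=\sum Q_1\otimes Q_2$. The potential drops out:
$$\sum\big(\tau(\mathbf xQ_1)\tau(Q_2)-\tau(Q_1)\tau(Q_2\mathbf x)\big)=\tau(Q[\mathbf x,\mathbf a]). \tag{2.4}$$
Let $Q=T'RT$ with $T'=(w'-\mathbf a)^{-1}$. Use $\mathbf xR=zR-1$ and $T'-T=(w-w')TT'$, and divide by $w-w'$. This gives
$$\tau(TT')\,K(z,w)=\tau\big(RT\,(z-\tau(T)-\mathbf x)\,T'\big), \tag{2.5}$$
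which holds for $w'=w$ by continuity.

### 2.2 A semicircular perturbation of the source

For $s>0$ let $\mathbf a_s=\mathbf a+s\mathbf x+\sqrt s\,\boldsymbol\sigma$. By the chain rule, the pair $(\mathbf x,\mathbf a_s)$ satisfies the first equation in (2.2) with field $V+sx^2/2$. Hence it satisfies (2.5).

In the rest of this section we write
$$T=(\xi-\mathbf a_s)^{-1},\qquad G_s(\xi)=\tau(T),\qquad\omega=\xi-sG_s(\xi),\qquad S=(\omega-\mathbf a-s\mathbf x)^{-1}.$$
Let $\mathbb E$ be the conditional expectation onto the von Neumann algebra generated by $\mathbf x,\mathbf a$, and let $Z$ belong to this algebra. We have $T=S+S(\sqrt s\,\boldsymbol\sigma-sG_s)T$. The second equation in (2.2) then gives the subordination formulas
$$\mathbb E[T]=S,\qquad \mathbb E[TZT^*]=SZS^*+s\,\tau(TZT^*)\,SS^*,\qquad 1-s\tau(SS^*)=\frac{\operatorname{Im}\xi}{\operatorname{Im}\omega}. \tag{2.6}$$

With $\eta=|\operatorname{Im}\xi|\le1$ and $g=|\operatorname{Im}G_s|$, it follows that
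$$\operatorname{Re}\big(1-s\tau(S^2)\big)\ge\frac{\eta}{\eta+sg}+2sg^2\ge c\,\eta^{2/3},$$
locally uniformly in $s>0$. Now differentiate $\omega+s\tau(S)=\xi$ and use $\tau(SS^*)\le1/s$. We find
$$\partial_\xi\tau(ZS),\ \partial_s\tau(ZS)=O(\eta^{-2/3}). \tag{2.7}$$
Thus $\tau(ZS)$ extends from either half-plane to real $\xi$, continuously in $(\xi,s)$. Unless stated otherwise, we take boundary values from above.

Let $\rho_s=-\pi^{-1}\operatorname{Im}G_s$ be the density of $\mathbf a_s$, and let $F_s$ be its distribution function. Define
$$b=\frac{\tau(\mathbf xSS^*)}{\tau(SS^*)}\in[-R_0,R_0],\qquad f=G_s+b.$$
Where $\rho_s(\xi)>0$ we have $\operatorname{Im}\omega>0$ and $s\tau(SS^*)=1$. There $f$ is real analytic in $(\xi,s)$, by the implicit function theorem.

We also have $\partial_s\tau\log(\xi-\mathbf a_s)=-\tau(\mathbf xS)-G_s^2/2$. Hence $F_s(\xi)$ is of class $C^1$ in $(\xi,s)$, and
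$$\pi\,dF=-\operatorname{Im}\big(f\,d\xi-\tfrac12f^2\,ds\big)\qquad\text{where }\rho_s(\xi)>0. \tag{2.8}$$

### 2.3 The zeros of $K$

Let $\mathcal L=\{(z,w):\operatorname{Im}z<0<\operatorname{Im}w,\ K(z,w)=0\}$.

**Proposition 1.** *(a) If $\operatorname{Im}z\operatorname{Im}w>0$, then $K(z,w)\ne0$.*

*(b) Let $(z,w)\in\mathcal L$, and put $s_*=\operatorname{Im}w/|\operatorname{Im}z|$ and $\xi_*=w+s_*z\in\mathbb R$. Then $\rho_{s_*}(\xi_*)>0$ and $f(\xi_*,s_*)=z$.*

*Proof.* Let $k(s)=1-\tau(RT)$, evaluated at $\xi=w+sz$. Then $k(0)=K(z,w)$, and $k(s)\to1$ as $s\to\infty$. While $\xi$ is not real, (2.2) and (2.5) give
$$k'(s)=\tau\big(RT(z-G_s-\mathbf x)T\big)=\tau(T^2)\,k(s)=-G_s'(\xi)\,k(s).$$
In case (a), $\xi$ is never real, so $k$ never vanishes.

In case (b), $k=0$ on $[0,s_*)$. By (2.7) the coefficient of the equation is integrable near $s_*$, so $k(s_*+)\neq0$. The jump of $k$ at $s_*$ is the boundary value of $\pm\tau(R(S-S^*))$, whose modulus is at most $2\pi\|R\|\rho_{s_*}(\xi_*)$. Hence $\rho_{s_*}(\xi_*)>0$.

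By (2.6) and the definition of $b$, we have $\mathbb E[T(\mathbf x-b)T^*]=S(\mathbf x-b)S^*$ and $\mathbb E[TT^*]=SS^*\operatorname{Im}\omega/\operatorname{Im}\xi$. For $s<s_*$, identity (2.5) with $T'=T^*$ therefore reads
$$(z-f)\,\tau(RSS^*)=\frac{\operatorname{Im}\xi}{\operatorname{Im}\omega}\,\tau\big(RS(\mathbf x-b)S^*\big).$$
As $s\uparrow s_*$, $\operatorname{Im}\omega$ has a positive limit, so the right side tends to zero. The limit of $\tau(RSS^*)$ has non-zero imaginary part. Thus $f\to z$. ∎

Near the real axis we have $\operatorname{Im}y(z)\le C|\operatorname{Im}z|$ for $\operatorname{Im}z<0$. Together with (2.3) and part (a), this gives the following.

**Gluing rule.** *Near a point with $z$ real and $\operatorname{Im}w>0$, the zero set of $E$ coincides with the graph of $y$ in $\{\operatorname{Im}z>0\}$, and with $\mathcal L$ in $\{\operatorname{Im}z<0\}$.*

## 3 Proof of Theorem 1

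The difficulty is that $y(z)$ may approach $\operatorname{supp}\nu$, where $E$ is not defined. We use the next lemma, proved in Appendix A.

**Lemma 1.** *Let $\nu$ be thick and $(x_0,w_0)\in\mathbb R^2$. There are $s_0>0$ and a ball $B\subset\mathbb C^2$ centered at $(x_0,w_0)$ such that no point of $\mathcal L\cap B$ satisfies $\operatorname{Im}w=s_0|\operatorname{Im}z|$.*

We also use Alexander's reflection theorem [Al]: *let $B\subset\mathbb C^2$ be a ball with real center, and let $\mathcal A$ be a closed analytic subset of $B\setminus\mathbb R^2$ of pure dimension one that is invariant under complex conjugation. Then the closure of $\mathcal A$ in $B$ is an analytic curve.*

### 3.1 Puiseux expansions

Let $x_0\in\mathbb R$, and let $w_0$ be a cluster value of $y$ at $x_0$ from the upper half-plane. We claim that near $(x_0,w_0)$ the graph of $y$ lies on an analytic curve which does not contain the line $z=x_0$. If $w_0\notin\operatorname{supp}\nu$, the curve $E=0$ will do, since $E(x_0,\cdot)\not\equiv0$.

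Otherwise take $s_0$ and $B$ from Lemma 1. Let $\mathcal A\subset B\setminus\mathbb R^2$ be the union of the sets
$$\{z\notin\mathbb R,\ w=y(z)\},\qquad\{K=0,\ |\operatorname{Im}w|>s_0|\operatorname{Im}z|>0\},\qquad\{z\in\mathbb R,\ w\notin\mathbb R,\ E=0\}.$$
Near a point with $w$ real and $z$ non-real, $\mathcal A$ is the graph of $y$. Near a point with $z$ real and $w$ non-real, it is the zero set of $E$. Where both are non-real, the second set is open and closed in $\{K=0\}$, by Proposition 1(a) and Lemma 1. So Alexander's theorem applies, and the claim follows.

The cluster set of $y$ at $x_0$ is connected, and by the claim its points are isolated. Hence $y$ has a limit at $x_0$. By the Weierstrass preparation theorem, $y$ has a convergent Puiseux expansion in an upper half-disc at $x_0$. Thus $\psi$ is continuous, and on each side of $x_0$ it is either positive or identically zero. By compactness, the support consists of finitely many intervals and contains finitely many zeros.

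If $\psi(x_0)>0$, the gluing rule shows that $y$ returns to itself after one turn around $x_0$. So $\psi$ is analytic there.

### 3.2 Local charts

**Proposition 2.** *Let $x_0\in\operatorname{supp}\mu$ and $\psi(x_0)=0$. There are $m\in\{1,2,3\}$, a sign $\varsigma$, and holomorphic functions*
$$z(u)=x_0+\varsigma u^m,\qquad w(u),$$
*on a disc $|u|\le r$, with $w(0)$ real and the following properties. If $m=1$, then $\varsigma=1$, and we let $\mathcal N$ be the punctured disc. If $m\ge2$, then $w$ is real on the real axis, and we let $\mathcal N$ be the upper half-disc.*

1. *$\mathcal N$ contains exactly one sector on which $\operatorname{Im}z>0$, called the $V$-sector. There $w=y(z)$.*
2. *The other sectors, called liquid, are mapped injectively into $\mathcal L$, with disjoint images.*
3. *On the rays separating the sectors, $\operatorname{Im}w>0$.*

*Proof.* Suppose that $\psi>0$ to the right of $x_0$. Continue $y$ through that interval to a function $y_1$ on a small lower half-disc. Let $O$ be the component of $\{\operatorname{Im}y_1>0\}$ adjacent to the interval. By the gluing rule and analytic continuation, the graph of $y_1$ over $O$ lies in $\mathcal L$. By Lemma 1 and connectedness, $\operatorname{Im}y_1>s_0|\operatorname{Im}z|$ on $O$. Hence $O$ is the whole half-disc.

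To the left of $x_0$, the boundary value of $\operatorname{Im}y_1$ is therefore positive or identically zero. If it is positive, the gluing rule shows that $y_1$ continues to $y$. Then $y$ is holomorphic at $x_0$, and $m=1$.

The same argument applies with left and right exchanged. Thus, unless $m=1$, the function $y$ continues to a sector with real boundary values on both sides. Its opening is $2\pi$ if $x_0$ is an endpoint and $3\pi$ otherwise. Schwarz reflection in $u$ gives $w$. If $m=3$, the two continuations to the lower half-disc are different, so their graphs are disjoint for small $r$. ∎

Write $w(u)=\sum w_iu^i$. Let $j$ be the least index for which $w_ju^j$ is not a real multiple of a power of $u^m$. It exists because $\psi\not\equiv0$ near $x_0$. Then $\psi\sim c|x-x_0|^{j/m}$.

For $m=2$, $j$ is odd. For $m=1$, positivity on both sides makes $j$ even. For $m=3$, it forces $\sin(j\pi/3)$ and $\sin(2j\pi/3)$ to have the same sign, so $j\equiv\pm1\pmod 6$. This proves Theorem 1. ∎

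## 4 Comparison of height functions

We now apply the above to the fields $V_p$, and $V$ denotes the unperturbed field. Let $F$ be the distribution function of $\mu$. We define a continuous *height function* $H(\chi,t)$ on $\Omega=\mathbb R\times(0,\infty)$.

For $t\le1$, $H(\cdot,t)$ is the distribution function of $(1-t)\mathbf a+t\mathbf x+\sqrt{t(1-t)}\,\boldsymbol\sigma$. For $t<1$ this element is $(1-t)\mathbf a_s$ with $s=t/(1-t)$.

For $t\ge1$ we put $z=\chi+i(t-1)$, and let $H$ be the Poisson integral of $F$ plus $\pi^{-1}\operatorname{Im}(\alpha z+\beta z^2)$. The gradient of $H$ is bounded on bounded subsets of this half-plane, since $y$ is locally bounded.

Consider the convex Lagrangian
$$\Lambda(\nabla H)=\frac{H_t^2}{2H_\chi}+\frac{\pi^2}6H_\chi^3\quad(t<1),\qquad\qquad\Lambda(\nabla H)=\frac\pi2|\nabla H|^2\quad(t>1).$$
We call a continuous function $\varphi$ of compact support in $\Omega$ *admissible* if it is locally Lipschitz on $t<1$, Lipschitz on $t\ge1$, and $H+\varphi$ is non-decreasing in $\chi$ for $t\le1$.

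**Lemma 2.** *For almost every limit triple and every admissible $\varphi$,*
$$\iint_\Omega\big[\Lambda(\nabla H+\nabla\varphi)-\Lambda(\nabla H)\big]\ge\int(V'(\chi)-\chi)\,\varphi(\chi,1)\,d\chi. \tag{4.1}$$

*Proof.* Let $\Sigma(\mu)=\iint\log|x-x'|\,d\mu\,d\mu$. We use the following result ([GZ] and [Gu, Section 2]). Start a Hermitian Brownian motion at time $t_0$ from bounded matrices whose spectral measures converge to $\mu_{t_0}$, with $\Sigma(\mu_{t_0})$ finite. Then its spectral measures satisfy a large deviation principle at speed $n^2$, with good rate function
$$\int_{t_0}^1\!\!\int\Lambda(\nabla H)\,d\chi\,dt-\tfrac12\big(\Sigma(\mu_1)-\Sigma(\mu_{t_0})\big),$$
where $H(\cdot,t)$ is the distribution function of $\mu_t$.

Add an independent Hermitian Brownian bridge to $(1-t)A+tM$. The result is a Brownian motion started at $A$ and weighted by $\exp(-n\operatorname{Tr}[V_p(M)-M^2/2])$, where $M$ is its endpoint. After the modification of Section 2.1, $V_p-x^2/2$ is bounded and continuous. Condition on the matrix at a rational time $t_0>0$, where the limiting density is bounded. By Varadhan's lemma, $H$ almost surely minimizes
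$$\int_{t_0}^1\!\!\int\Lambda(\nabla H)+\int(V_p-x^2/2)\,d\mu-\tfrac12\Sigma(\mu) \tag{4.2}$$
among paths with the same value at $t_0$.

Choose $t_0$ below the support of $\varphi$, and let $\varphi^*$ be the Poisson integral of $\varphi(\cdot,1)$. Replacing $H$ by $H+\varphi$ changes the last two terms of (4.2) by
$$-\int(V'-\chi)\varphi(\chi,1)\,d\chi+\pi\iint_{t>1}\nabla H\cdot\nabla\varphi+\frac\pi2\iint_{t>1}|\nabla\varphi^*|^2.$$
Dirichlet's principle now gives (4.1). ∎

The right side of (4.1) does not depend on $p$. Let $H,\tilde H$ belong to parameters $p,\tilde p$, and put $D=\tilde H-H$. Fix a large $R_1$ and let
$$\Omega'=\{|\chi|<R_1,\ 0<t\le1\}\cup\{t\ge1,\ |z|<R_1\}.$$
The distribution functions of $\mathbf a_s$ and $\mathbf a+\sqrt s\boldsymbol\sigma$ differ by $O(\sqrt s)$, because the latter has density $O(s^{-1/2})$. So $D$ extends continuously to $\overline{\Omega'}$, and it vanishes on $\partial\Omega'$ off the semicircle.

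Let $U\subset\{D<c\}$ be open and relatively compact in $\Omega$. Let $\eta:U\to[0,1]$ be locally Lipschitz with bounded gradient, and equal to $1$ outside a compact set $Z$. Assume that $\varphi=\eta\,(c-D)\mathbf 1_U$ is continuous. Let $Z'\subset U\setminus Z$ be compact. Assume finally that on $(Z\cup Z')\cap\{0<t<1\}$ the gradients of $H,\tilde H$ are bounded and their $\chi$-derivatives are bounded away from zero.

**Lemma 3.** *(a) In this situation, with $J=\Lambda'(\nabla\tilde H)-\Lambda'(\nabla H)$,*
$$\iint_{Z'}J\cdot\nabla D\le\iint_{U\cap Z}J\cdot\nabla\varphi. \tag{4.3}$$

*(b) Every component of $\{D<c\}$ or $\{D>c\}$ in $\overline{\Omega'}$ meets $\partial\Omega'$.*

*(c) We have $\sup_{\Omega'}|D|\le C|\tilde p-p|$, locally uniformly in the parameters.*

*Proof.* For small $\theta>0$, the function $\theta\varphi$ is admissible for $\tilde H$, and $-\theta\varphi$ is admissible for $H$. Adding the two inequalities (4.1) gives
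$$\iint_U\big[\Lambda(\nabla\tilde H+\theta\nabla\varphi)+\Lambda(\nabla H-\theta\nabla\varphi)-\Lambda(\nabla\tilde H)-\Lambda(\nabla H)\big]\ge0. \tag{4.4}$$
On $U\setminus Z$ we have $\nabla\varphi=-\nabla D$, so the integrand is non-positive there by convexity. Discard $U\setminus(Z\cup Z')$, divide by $\theta$, and let $\theta\to0$. This proves (a).

Suppose that a component of $\{D<c\}$ misses $\partial\Omega'$. After lowering $c$ slightly, we obtain a non-empty relatively compact component $U$. Take $\eta=1$. Then the integrand in (4.4) vanishes almost everywhere. Strict convexity in $H_\chi$ gives $D_\chi=0$ in $U$, which is incompatible with $D=c$ on $\partial U$. Exchanging $H$ and $\tilde H$ completes (b).

Let $d=\sup_{\Omega'}|D|$. The function $\tilde F-F$ is bounded by $d$ and supported in $[-R_0,R_0]$. For large $R_1$, its Poisson integral is at most $d/2$ on the semicircle. By (b), $d\le d/2+C|\tilde p-p|$, which is (c). ∎

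For $\tilde p=p$, part (c) confirms that $H$ and $\mu$ do not depend on the choice of the limit triple.

## 5 Proof of Theorem 2

A *chart* is a triple $\mathfrak c=(p,x_0,w)$ as in Proposition 2. Its *type* is $(m,\varsigma,j,r)$, where we take $r$ rational. It is *singular* if $(m,j)\neq(2,1)$. Every $p$ with a non-regular measure has a singular chart. There are countably many types. The charts of one type form a separable metric space, with the supremum norm on $w$.

Fix a singular chart $\mathfrak c=(p,x_0,w)$. For charts $\hat{\mathfrak c}=(\hat p,\hat x_0,\hat w)$ of the same type, define
$$\ell(\hat{\mathfrak c})=\begin{cases}\hat w(0)-w'(0)\,\hat x_0,&m=1,\\ 2\varsigma\hat w(0)-w''(0)\,\hat x_0,&m=2,\\ \hat x_0,&m=3.\end{cases} \tag{5.1}$$
This number is real. For $m=1$ that follows from $j\ge2$.

**Proposition 3.** *There is $C$ such that any two charts $\mathfrak c_1,\mathfrak c_2$ of this type that are sufficiently close to $\mathfrak c$ satisfy $|p_1-p_2|\le C|\ell(\mathfrak c_1)-\ell(\mathfrak c_2)|$.*

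Thus, near $\mathfrak c$, the parameter $p$ is a Lipschitz function of one real variable. Countably many such neighborhoods cover all singular charts, so Proposition 3 implies Theorem 2.

We prove it by contradiction. Suppose that $\mathfrak c_k,\tilde{\mathfrak c}_k\to\mathfrak c$, and that
$$\epsilon_k=|\tilde p_k-p_k|>0,\qquad\ell(\tilde{\mathfrak c}_k)-\ell(\mathfrak c_k)=o(\epsilon_k). \tag{5.2}$$
Let $D_k$ be the difference of the corresponding height functions.

### 5.1 The height function in a chart

Write $\zeta_t=tz+(1-t)w$. For any chart, define $X:\mathcal N\to\Omega'$ by
$$X=(\operatorname{Re}z,\ 1+\operatorname{Im}z)\ \text{ on the $V$-sector},\qquad X=(\zeta_t,t),\quad t=\frac{\operatorname{Im}w}{\operatorname{Im}w-\operatorname{Im}z},\ \text{ on liquid sectors}.$$
This map is continuous. By Proposition 1(b), $X(u)$ determines $(z,w)$. So $X$ is a homeomorphism onto an open set.

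On liquid sectors, (2.8) and Proposition 1(b) give
$$\pi\,dH=-\operatorname{Im}\big((z-w)\,d\chi-\tfrac12(z-w)^2dt\big),\qquad d\chi-(z-w)\,dt=\zeta_t'(u)\,du. \tag{5.3}$$
Here $\zeta_t'(u)\ne0$. Indeed, otherwise $dX=0$, since $z-w$ is not real, whereas $z=f$ is a smooth function of $X$ and $z'(u)\ne0$. On the separating rays, $\zeta_t'=z'\ne0$. Hence $X$ is a diffeomorphism on each sector up to these rays. Moreover $\pi H_\chi=\operatorname{Im}(w-z)>0$ on liquid sectors up to these rays.

On liquid sectors the Hessian of $\Lambda$ at $\nabla H$ is the quadratic form $|g_t+(z-w)g_\chi|^2/H_\chi$, of determinant $\pi^2$. By (5.3), $\partial_t+(z-w)\partial_\chi$ is a multiple of $\partial_{\bar u}$. Therefore
$$\Lambda''(\nabla H)(\nabla g,\nabla\varphi)\,d\chi\,dt=\pi\,\nabla_ug\cdot\nabla_u\varphi\ d^2u. \tag{5.4}$$
This identity also holds on the $V$-sector, where $X$ is conformal.

Substituting $f=z$ and $\xi=w+sz$ in (2.8), and integrating, we get
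$$\pi H(X(u))=\pi F(x_0)+\operatorname{Im}\int_0^uw\,dz-\begin{cases}\operatorname{Im}V(z)&\text{on the $V$-sector},\\ \operatorname{Im}z\,\operatorname{Re}w&\text{on liquid sectors}.\end{cases} \tag{5.5}$$
The first line comes directly from the definitions of $H$ and $y$. The constants agree by continuity.

Now take two charts of the same type. Put
$$h=\tilde x_0-x_0,\qquad\Delta=\tilde w-w,\qquad\delta(\varrho)=|h|+\sup_{|u|\le\varrho}|\Delta|,\qquad\Theta(u)=\int_0^u(\Delta\,dz-h\,dw).$$
Let $\delta=\delta(r/2)$. Suppose that $\tilde X(\tilde u)=X(u)$, with $u,\tilde u$ in a fixed disc of radius less than $r/2$. Then
$$\pi D(X(u))=\pi\big(\tilde F(\tilde x_0)-F(x_0)\big)+\operatorname{Im}\Theta(u)+O\big(\delta^2+|\tilde u-u|^2\big). \tag{5.6}$$

To see this, let $z_1=\tilde z(\tilde u)-z(u)$ and $w_1=\tilde w(\tilde u)-w(u)$. To first order, the integral in (5.5) changes by $\Theta+wz_1-hw(0)$, and $hw(0)$ is real. On the $V$-sector, $z_1=0$. On a liquid sector the remaining first order terms are $\operatorname{Im}w\operatorname{Re}z_1-\operatorname{Im}z\operatorname{Re}w_1$. They cancel, because $(\operatorname{Re}z_1,\operatorname{Re}w_1)$ and $(\operatorname{Im}z,\operatorname{Im}w)$ are both orthogonal to $(t,1-t)$.

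### 5.2 Lipschitz dependence of the charts

We use this notation for the pair $\mathfrak c_k,\tilde{\mathfrak c}_k$.

**Lemma 4.** *There is $r_1>0$ such that $\delta_k(r_1)\le C\epsilon_k$.*

*Proof.* We drop the index $k$. Let
$$e(u)=\big|\operatorname{Im}u\cdot\operatorname{Im}z\cdot\operatorname{Im}w\cdot z'w'\cdot(z'\operatorname{Im}w-w'\operatorname{Im}z)\big|.$$
As $k\to\infty$, $e^2$ converges smoothly on $|u|\le r/2$ to a real analytic function. The limit is not identically zero, since $\zeta_t'\ne0$ on liquid sectors. So near each point some directional derivative of $e^2$ of fixed order is bounded away from zero. The standard sublevel estimate gives $\kappa\in(0,1/2m)$ such that $\{e<\delta^{1/4}\}$ has area $O(\delta^\kappa)$ in this disc.

Let $r_1<r_2<r/2$. Take $u\in\mathcal N$ with $|u|\le r_2$ and $e(u)\ge\delta^{1/4}$. Freeze $t$ at its value at $u$, with $t=1$ on the $V$-sector. Then $|\zeta_t'(u)|\ge c\delta^{1/4}$. By Rouché's theorem there is $\tilde u=u+O(\delta^{3/4})$ with $\tilde\zeta_t(\tilde u)=\zeta_t(u)$. It lies in the same sector as $u$, so $\tilde X(\tilde u)=X(u)$.

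Since $\psi\le C|x-x_0|^{1/m}$, Lemma 3(c) shows that the constant term in (5.6) is $O(\epsilon+|h|^{1+1/m})$. Hence $\operatorname{Im}\Theta(u)=O(\epsilon+\delta^{1+\kappa})$. At the excluded points we still have $\Theta=O(\delta)$.

It follows that the $L^1$ norm of $\operatorname{Im}\Theta$ on $|u|\le r_2$ is $O(\epsilon+\delta^{1+\kappa})$. If $\mathcal N$ is a half-disc, we use here that $\Theta$ is real on the real axis. As $\operatorname{Im}\Theta$ is harmonic,
$$\sup_{|u|\le r_1}|\Theta'|\le C(\epsilon+\delta^{1+\kappa}).$$

We have $\Theta'=m\varsigma u^{m-1}\Delta-hw'$. Its coefficient of $u^{j-1}$ is $m\varsigma\Delta_{j-m}-jh\,w_j$. Both charts have the same $j$. If $m\nmid j$, the first term therefore vanishes. If $m\mid j$, it is real, while $\operatorname{Im}w_j$ stays away from zero. In both cases $|h|\le C\sup|\Theta'|$, and the same bound for $\Delta$ follows on $|u|=r_1$. So
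$$\delta(r_1)\le C\big(\epsilon+\delta(r/2)^{1+\kappa}\big).$$

By the three circles theorem, $\delta(r/2)\le C\delta(r_1)^\vartheta$ with $\vartheta=\log2/\log(r/r_1)$. Choose $r_1$ so close to $r/2$ that $(1+\kappa)\vartheta>1$. Since $\delta(r_1)\to0$, the last term can be absorbed. ∎

### 5.3 The limit of the differences

Pass to a subsequence along which $h_k/\epsilon_k\to\dot x$, $\Delta_k/\epsilon_k\to\dot w$ near $0$, and $(\tilde p_k-p_k)/\epsilon_k\to(\dot\alpha,\dot\beta)\ne0$. Let $g_k$ be $\pi D_k/\epsilon_k$ with the constant term of (5.6) removed. From now on $X$, $z$ and $w$ refer to $\mathfrak c$, and we shrink $\mathcal N$.

Over a compact subset of $\mathcal N$, the implicit function theorem and (5.5) express $H$ as a smooth function of the point of $\Omega$ and of the data $(x_0,w)$. This holds on each side of the line $t=1$, up to that line. With (5.6) we conclude that
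$$g_k\circ X\to\operatorname{Im}\dot\Theta,\qquad\dot\Theta=\int_0^u(m\varsigma u^{m-1}\dot w-\dot xw')\,du, \tag{5.7}$$
locally uniformly on $\mathcal N$, together with first derivatives on each sector.

On $t\ge1$ we have
$$\pi D_k/\epsilon_k=\operatorname{Im}\big((\dot\alpha+o(1))z+(\dot\beta+o(1))z^2+O(1/z)\big). \tag{5.8}$$
The last term is holomorphic off $[-R_0,R_0]$, and its bound is uniform in $k$ by Lemma 3(c). So no limit of $g_k$ is constant on an open subset of the half-plane. Hence $\dot\Theta\not\equiv0$.

By (5.1) and (5.2), $\dot\Theta'(0)=0$ if $m=1$, and $\dot\Theta'(0)=\dot\Theta''(0)=0$ if $m\ge2$. For $m=2$ we use here that $w'(0)=0$ in a singular chart.

Make a conformal change of $u$, real in the half-disc case. Multiply $g_k$ by a positive constant, and exchange the two sequences if necessary. We may then assume that $\mathcal N$ has radius $1$ and
$$g_k\circ X\to\operatorname{Im}u^d,\qquad\text{with }d\ge2\text{ on the punctured disc, or }d\ge3\text{ on the half-disc}. \tag{5.9}$$

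Now fix $R_1$ large. By (5.8), for large $k$ a multiple of $D_k(R_1e^{i\theta})$ is $C^2$-close on $[0,\pi]$ to $\sin2\theta$ if $\dot\beta\ne0$, and to $\sin\theta$ if $\dot\beta=0$. On the rest of $\partial\Omega'$ we have $D_k=0$. So $\partial\Omega'$ consists of two arcs on which $g_k$ is weakly monotone. By Lemma 3(b),
$$\text{for every }c,\text{ the sets }\{g_k>c\}\text{ and }\{g_k<c\}\text{ are path connected in }\overline{\Omega'}. \tag{5.10}$$
We show that (5.9) and (5.10) lead to a contradiction. We identify $\mathcal N$ with $X(\mathcal N)$, and take $k$ large.

### 5.4 Four or more nodal sectors

Suppose that $\mathcal N$ is a punctured disc, or that $d\ge4$. The points $u_l=\frac12e^{i\pi(l-1/2)/d}$, $l=1,\dots,4$, lie in $\mathcal N$. At these points $\operatorname{Im}u^d$ takes the alternating values $\pm2^{-d}$.

Join $u_1$ to $u_3$ by two radial segments and an arc of radius $1/8$. Join $u_2$ to $u_4$ in the same way, with radius $1/16$. These paths cross exactly once. Put $c=2^{-d-1}$. Then $g_k>-c$ on the first path and $g_k<c$ on the second.

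By (5.10), we can close the first path within $\{g_k>c\}$ and the second within $\{g_k<-c\}$. This creates no new intersections between them. But two closed plane curves cannot meet in just one simple crossing.

### 5.5 Three nodal sectors

It remains to treat the half-disc with $d=3$, where we need (4.3). For small $\varrho$, put
$$c=\varrho^3/16,\qquad Z=\{\varrho/2\le|u|\le\varrho,\ \pi/6\le\arg u\le5\pi/6\}.$$
Let $\Gamma$ be the outer arc of $Z$. On the straight sides of $Z$ we have $\operatorname{Im}u^3\ge2c$, and at the ends of $\Gamma$ it equals $16c$. Close $\Gamma$ by a path in $\{g_k>2c\}$, and consider the winding number of the resulting curve. It vanishes at all points of $\partial\Omega'$ off the curve.

The closing path avoids the subarc $\Gamma\cap\{\operatorname{Im}u^3\le3c/2\}$, which contains $\Gamma\cap\{g_k\le c\}$. So the winding number is constant along each side of this subarc, and the two values differ by one.

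The outer value is zero. Indeed, the segment from $i\varrho$ to $2i\varrho$ leads, without meeting the curve again, into $\{g_k<-2\varrho^3\}$. That set avoids the curve, and it reaches $\partial\Omega'$ by Lemma 3(b).

Let $U$ be the set of points off the curve at which $g_k<c$ and the winding number is non-zero. It is relatively compact in $\Omega'$, and it touches $\Gamma$ only from the inner side. Let $\eta=2(1-|u|/\varrho)$ on $Z$ and $\eta=1$ elsewhere. Then $\eta(c-g_k)\mathbf 1_U$ is continuous.

The connected set
$$Y=\{|u|<1/2,\ 0<\arg u<\pi/6,\ \operatorname{Im}u^3<c\}$$
is disjoint from $Z$. It is joined to the inner side of $\Gamma$ within $\{\operatorname{Im}u^3<c\}$, along the circle $|u|=\varrho/4$ and the imaginary axis. So any compact $Z'\subset Y$ lies in $U$ for large $k$.

Apply (4.3), divide by $\epsilon_k^2$, and let $k\to\infty$, using (5.4) and (5.7). Then let $Z'$ exhaust $Y$. With $g=\operatorname{Im}u^3$ we obtain
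$$\int_Y|\nabla g|^2\,d^2u\le\int_Z|\nabla g|\big(|\nabla g|+|c-g||\nabla\eta|\big)\,d^2u=O(\varrho^6).$$
The left side is the area of the image of $Y$ under $u\mapsto u^3$, which is at least $c/10=\varrho^3/160$. For small $\varrho$ this is a contradiction. Proposition 3 and Theorem 2 are proved. ∎

## 6 Proof of Theorem 3

### 6.1 The curve and its charts

In the model (1.3), apply (2.1) to each matrix given the other. With probability tending to one, $\|M\|\le C+\|A\|/2$ and $\|A\|\le C+\|M\|/2$. So both norms are bounded, and Section 2 applies to the pair in both orders.

Let $\nu$ be the law of $\mathbf a$, and put $\hat y(w)=W'(w)-\tau((w-\mathbf a)^{-1})$. Then $(z-\hat y(w))K$ is holomorphic across real $w$. We obtain a second gluing rule. Near a point with $w$ real and $\operatorname{Im}z<0$, the zero set of this function is the graph $z=\hat y(w)$ in $\{\operatorname{Im}w<0\}$, and it is $\mathcal L$ in $\{\operatorname{Im}w>0\}$.

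Lemma 1 is not needed. The function $(z-\hat y(w))(w-y(z))K(z,w)$ is holomorphic in a neighborhood of $\mathbb R^2$, off the compact set $\operatorname{supp}\mu\times\operatorname{supp}\nu$. By Hartogs' theorem it extends across this set. It does not vanish identically on any line $z=x_0$. So Section 3.1 applies to $y$, and by symmetry to $\hat y$. This proves the first assertion.

Let $x_0\in\operatorname{supp}\mu$ be a zero of $\psi$. Parametrize the Puiseux branch of $y$ injectively by a small disc. In the punctured disc we consider three kinds of labeled sectors:

- the $V$-sector, a component of $\{\operatorname{Im}z>0\}$ on which $w=y(z)$;
- at most one $W$-sector, a component of $\{\operatorname{Im}w<0\}$ on which $z=\hat y(w)$;
- the liquid sectors, components of $\{\operatorname{Im}z<0<\operatorname{Im}w\}$ that lie in $\mathcal L$.

On each side of a sector, either $z$ and $w$ are both real, or one of the gluing rules supplies a unique neighbor. The sectors reached from the $V$-sector therefore form a cycle, or a chain with real ends. At least one of them is liquid.

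Lay these sectors side by side. The argument of $z-x_0$ increases by $2\pi m$ along a cycle, and by $\pi m$ with $m\ge2$ along a chain. We obtain a chart $z=x_0+\varsigma u^m$, $w=w(u)$. For a cycle, $\mathcal N$ is a punctured disc and $\varsigma=1$. For a chain, $\mathcal N$ is a half-disc and $w$ is real on the real axis.

### 6.2 Comparison and transversality

By Laplace's method for the two spectra, as in [Gu, Section 3], the limit minimizes (4.2) with $t_0=0$, with $\nu$ free, and with the additional terms $\int(W-x^2/2)\,d\nu-\frac12\Sigma(\nu)$.

Take $\Omega=\mathbb R^2$. For $t\le0$, let $H$ be the Poisson integral of the distribution function of $\nu$, and let $\Lambda=\frac\pi2|\nabla H|^2$. Admissible functions are now also Lipschitz on $t\le0$, and monotonicity is required for $0\le t\le1$. The proof of Lemma 2 gives (4.1) with the extra term $\int(W'-\chi)\varphi(\chi,0)\,d\chi$ on the right. This term does not depend on $p$.

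Add the lower half-plane to $\Omega'$, attached along $|\chi|<R_1$. The result is a Jordan domain on the sphere. The function $D$ tends to zero at infinity in this domain, and still vanishes on the boundary off the semicircle. So Lemma 3 and (5.10) hold with the same proofs.

On the $W$-sector we set $X=(\operatorname{Re}w,\operatorname{Im}w)$, and use $\zeta_0=w$ in Lemma 4. There (5.4) holds by conformality, and the last term of (5.5) is $\operatorname{Im}(zw-W(w))$. Formula (5.6) follows as before, now with $w_1=0$.

We add to the type of a chart the shape of $\mathcal N$, the position of the $V$-sector, the presence of a $W$-sector, and the vanishing order $q$ of $w-w(0)$. We take $r$ so small that $(w-w(0))^{1/q}$ is univalent. We also regard the direction of the $W$-sector at $0$ as a coordinate of the chart. The $W$-sector is an exact sector in the coordinate $(w-w(0))^{1/q}$, and this coordinate differs by $O(\delta)$ between nearby charts. So $u$ and $\tilde u$ in Lemma 4 again lie in sectors of the same kind.

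A chain with $m=2$ and $j=1$ is a square root edge, and we call all other charts singular. We use the first line of (5.1) for cycles with $m=1$, where $w'(0)$ is real because $\psi\ge0$. We use the second line for chains with $m=2$, and $\ell=\hat x_0$ in all other cases. In those cases $\dot x=0$ gives $\dot\Theta=O(u^m)$. Hence (5.9) always holds, and Sections 5.4 and 5.5 give the second assertion.

Finally, both limiting measures depend continuously on $(p,p')$, by Lemma 3(c). In view of the Puiseux expansions, regularity means that $\psi$ is comparable to the square root of the distance to the complement of finitely many disjoint intervals. This is a Borel condition. The last assertion now follows from symmetry and Fubini's theorem. ∎

## Appendix A. Proof of Lemma 1

By shifting $\mathbf a$ and $V'$, we may take $w_0=0$. Suppose that the lemma fails. Then for every $s>0$, the point $(x_0,0)$ is a limit of points of $\mathcal L$ with $\operatorname{Im}w=s|\operatorname{Im}z|$. By Proposition 1(b), at these points
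$$\omega=w+sb,\qquad\tau(S)=z-b,\qquad s\tau(SS^*)=1.$$
For small $s$, the last identity forces $0\in\operatorname{supp}\nu$.

Let $\kappa_s$ be the law of $\mathbf a+s\mathbf x$. By Fatou's lemma and uniform integrability, we obtain real numbers $\omega_s$ with
$$|\omega_s|\le R_0s,\qquad\int\frac{d\kappa_s(\lambda)}{(\lambda-\omega_s)^2}\le\frac1s,\qquad\Big|\int\frac{d\kappa_s(\lambda)}{\lambda-\omega_s}\Big|\le C. \tag{A.1}$$
The quantile functions of $\kappa_s$ and $\nu$ differ by at most $R_0s$. So (A.1) gives $\nu([-s,s])\le Cs$, and $0$ is not an isolated point of the support.

Suppose that $0$ is an endpoint, say a left one. Near $0$, the support of $\kappa_s$ lies in $[-R_0s,\infty)$. By the second bound in (A.1), the region $\lambda<\omega_s$ contributes $O(1)$ to the last integral. By thickness, the region $\lambda>\omega_s$ contributes at least $c\log(1/s)-C$. This contradicts (A.1).

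So $0$ is an interior point. Let $\mathbf e$ be the spectral projection of $\mathbf a$ for $[-r,r]$. Then $\tau(\mathbf e)$ is comparable to $r$. Put $\bar x=\tau(\mathbf e\mathbf x)/\tau(\mathbf e)$. We claim that
$$\|\mathbf e(\mathbf x-\bar x)\mathbf e\|_2^2=o(r)\qquad\text{as }r\to0. \tag{A.2}$$

Let $\mathfrak b(\mathbf a)$ be the conditional expectation of $\mathbf x$ given $\mathbf a$. Let $\varpi$ be the positive measure defined by $\iint g(a)h(a')\,d\varpi=\tau(g(\mathbf a)\mathbf xh(\mathbf a)\mathbf x)$. Its marginals are at most $R_0^2\nu$. Identity (2.4) with $Q=g(\mathbf a)\mathbf xh(\mathbf a)$ gives
$$(\mathfrak b(a)-\mathfrak b(a'))\,d\nu(a)\,d\nu(a')=(a-a')\,d\varpi.$$
Hence $\mathfrak b$ has a non-decreasing version, and
$$\int_{a'\ne a}\frac{\mathfrak b(a)-\mathfrak b(a')}{a-a'}\,d\nu(a')\le R_0^2\qquad\text{for $\nu$-almost every }a.$$
A jump of $\mathfrak b$ at $0$ would make this integral diverge logarithmically as $a\to0$. So $\mathfrak b$ is continuous at $0$.

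In the corner cut out by $\mathbf e$, use the normalized trace $\phi=\tau/\tau(\mathbf e)$. Let $\mathbf X=\mathbf e(\mathbf x-\bar x)\mathbf e$, and let $\mathbf B$ be $\mathbf e\mathbf a/r$ minus its mean. Both are bounded and centered. By thickness, $\phi(\mathbf B^2)\ge c$. By the continuity of $\mathfrak b$, $\phi(\mathbf X\mathbf B)\to0$.

Apply (2.4) with $Q=\mathbf{BX}$. This gives
$$\phi(\mathbf{XB})=\frac r{\tau(\mathbf e)}\big(\phi(\mathbf B^2\mathbf X^2)-\phi(\mathbf{BXBX})\big)=\frac r{2\tau(\mathbf e)}\,\phi\big(|[\mathbf X,\mathbf B]|^2\big).$$
So the commutator tends to zero in $L^2(\phi)$. The choices $Q=\mathbf{BXBX}$ and $Q=\mathbf B^2\mathbf X^2$ then give
$$\phi(\mathbf{XB})^2+\phi(\mathbf{BXBX})\to0,\qquad\phi(\mathbf B^2\mathbf X^2)-\phi(\mathbf B^2)\phi(\mathbf X^2)\to0.$$
Together these imply $\phi(\mathbf X^2)\to0$, which is (A.2).

To finish, fix $0<\varepsilon<1$ and $L\ge4R_0+2$, and take $r=Ls$. Put
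$$S=(\omega_s+i\varepsilon s-\mathbf a-s\mathbf x)^{-1},\qquad T=(\omega_s+i\varepsilon s-s\bar x-\mathbf a)^{-1}.$$
Then $\|S\|_2^2\le1/s$ by (A.1), while $\|\mathbf eT\|_2^2\ge c/(\varepsilon s)$ by thickness.

The identity $S=T+sT(\mathbf x-\bar x)S$ gives $\|(1-\mathbf e)S\|\le C/(L\varepsilon s)$. Multiply the same identity on the left by $\mathbf e$, and split the last factor as $\mathbf eS+(1-\mathbf e)S$. We obtain
$$\|\mathbf eT\|_2\le s^{-1/2}+\frac{\|\mathbf X\|_2}{\varepsilon^2s}+\frac C{L\varepsilon}\|\mathbf eT\|_2.$$
Choose $L\ge2C/\varepsilon$ and let $s\to0$. By (A.2) we get $c/\varepsilon\le4$, which is false for small $\varepsilon$. ∎

## Appendix B. Examples with quadratic $V$

Let $V(x)=x^2/2$. In the field $V_p$, the limiting distribution of $(1+2\beta)M+\alpha$ is the free convolution of $\nu$ with a semicircle law of variance $1+2\beta$. If $\nu$ is symmetric, its density vanishes at $0$ exactly when $(1+2\beta)\int a^{-2}d\nu(a)\le1$, see [Bi].

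For $\nu=\frac12(\delta_{-2}+\delta_2)$, the two intervals of the support touch at $\beta=3/2$, for every $\alpha$. So the exceptional set in Theorem 2 can contain a line.

For the measure $d\nu=a^2\,da/18$ on $[-3,3]$, which is not thick, we have $\int a^{-2}d\nu=1/3$. The density then has an interior zero for all $\alpha$ and all $0<\beta<1$. So Theorem 2 fails without a lower bound on the source.
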